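\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sing}{SS}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\g}{\mathfrak g}
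\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\la}{\mathrm{la}}
\newcommand{\Mbar}{\overline M}
\newcommand{\Lbar}{\overline\Lambda}
\newcommand{\wtimes}{\mathbin{\widehat\otimes}}
\newcommand{\eps}{\varepsilon}

\title{Infinitesimal characters and reduction modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an admissible Banach representation of a $p$-adic reductive
group is finite under the centre of the enveloping algebra if and only if its
reduction modulo $p$ has nilpotent singular support, a condition which we
define using Higgs fields on the Fargues--Fontaine curve. We deduce that this
finiteness is preserved by congruences and by flat deformations, and that for
$\GL_2(F)$ it can be read off from the Gelfand--Kirillov dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

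For a real reductive group, finiteness under the centre $Z(\g)$ of the
enveloping algebra marks out the representations one can work with. Among
admissible representations it is equivalent to finite length, and it is part
of the definition of an automorphic form.

The same condition matters for $p$-adic Banach representations of $p$-adic
groups. Dospinescu, Pa\v{s}k\=unas and Schraen \cite{DPS} proved it for many
Hecke eigenspaces in completed cohomology, and it underlies the recent
finiteness theorems for these spaces. However, it does not follow from
irreducibility, and no characterisation of the representations satisfying it
has been available. We give one in this paper, for every reductive group and
every prime $p$.

\subsection{Quick overview}

We first attach to an admissible smooth mod $p$ representation a singular
support, which is a set of Higgs fields on the Fargues--Fontaine curve
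(section \ref{sec_SS}).

Our main result (theorem \ref{main}) says that an admissible Banach
representation is $Z(\g)$-finite exactly when the singular support of its
reduction consists of nilpotent Higgs fields. Thus a property of the action of
the Lie algebra on locally analytic vectors depends only on the reduction
modulo $p$, on which the Lie algebra does not act.

We then apply this to congruences and families (theorem \ref{families}), and
to representations of small dimension (theorem \ref{dimension}).

\subsection{The existence problem}

Let $G$ be a connected reductive group over $\Qp$ with Lie algebra $\g$. Let
$L$ be a finite extension of $\Qp$, with ring of integers $\OO$, uniformiser
$\varpi$ and residue field $k$, and let $Z(\g)$ be the centre of
$U(\g)\otimes L$. Let $\Pi$ be an admissible $L$-Banach representation of an
open subgroup of $G(\Qp)$. We say that $\Pi$ is \emph{$Z(\g)$-finite} if its
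space $\Pi^{\la}$ of locally analytic vectors is killed by an ideal of finite
codimension in $Z(\g)$. This means that $\Pi^{\la}$ has a finite filtration
whose graded pieces have infinitesimal characters, after enlarging $L$.

Dospinescu and Schraen \cite{DS} conjectured that $\Pi^{\la}$ has an
infinitesimal character whenever $\Pi$ is absolutely irreducible. This holds
for the representations in the $p$-adic Langlands correspondence for
$\GL_2(\Qp)$ \cite{Dos}, but Fu \cite{Fu} has constructed counterexamples for
the quaternion algebra over $\Qp$. The general method for producing
infinitesimal characters is the interpolation argument of
\cite[Thm.~1.1]{DPS}. It requires a family with a projectivity property, enough
locally algebraic vectors, and a candidate for the answer, supplied by the Sen
operator of a family of Galois representations. See \cite{IM} for recent
results on $\GL_n$ over CM fields.

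An infinitesimal character is known to constrain the reduction. It bounds the
Gelfand--Kirillov dimension \cite{DPS2}. For inner forms of $\GL_2$ and $p>2$,
Sorgdrager \cite{Sor} shows that a graded module attached to the reduction is
killed by a power of a ``Casimir ideal''; this condition is exploited in
\cite{Zhao,DLLM}. To our knowledge, no result in the converse direction was
known.

\subsection{Singular support and infinitesimal characters}

Choose a small compact open subgroup $K$ and a $K$-stable unit ball in $\Pi$,
and let $\pi$ be its reduction modulo $\varpi$. For $Y\in\g$, the operators
$\exp(p^mY)$ on $\pi$ commute in the limit $m\to\infty$. Their asymptotic joint
eigenvalues are characters $\xi:\g\to 1+\mm_C$, where $C$ runs over complete
algebraically closed non-archimedean fields of characteristic $p$. These form
the \emph{singular support} $\Sing(\pi)$, see definition \ref{def_SS}. It does
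not depend on the choices. The logarithm identifies $1+\mm_C$ with the sections
of $\OO(1)$ on the Fargues--Fontaine curve $X_C$, so that
\[\xi\in H^0(X_C,\g^*\otimes\OO(1)).\]
We call $\pi$ \emph{nilpotent} if every $\xi\in\Sing(\pi)$ takes its values in
the nilpotent cone.

A character $\chi$ of $Z(\g)$, with values in a finite extension $E$ of $L$,
\emph{occurs} in $\Pi$ if it has a non-zero eigenvector in
$\Pi^{\la}\otimes_LE$.

\begin{thm}\label{main}
Let $\Pi$ be an admissible Banach representation of an open subgroup of
$G(\Qp)$. The following are equivalent:
\begin{itemize}
\item[(i)] $\Pi$ is $Z(\g)$-finite;
\item[(ii)] for each $z\in Z(\g)$, the values $\chi(z)$ of the characters
occurring in $\Pi$ are bounded;
\item[(iii)] the reduction $\pi$ is nilpotent.
\end{itemize}
\end{thm}

One cannot ask for a single infinitesimal character in (i). If $V$ is a
non-trivial irreducible algebraic representation, then $V\oplus\mathbf 1$ has
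trivial reduction once $K$ is small enough.

Condition (iii) is modelled on the nilpotent singular support condition of the
geometric Langlands programme \cite{NY,AGKRRV}, with $\OO(1)$ in place of the
canonical bundle. We only use this as an analogy. Our definition also owes
something to Howe's wave front set \cite{Howe}. Higgs bundles on $X_C$ have
been studied from another point of view by Fong \cite{Fong}.

Let us explain the main implication, (iii)$\Rightarrow$(i). Suppose that some
$z\in Z(\g)$ satisfies no polynomial equation on $\Pi^{\la}$. Then the dual of
$\Pi^{\la}$, at a large radius of analyticity, has a non-zero submodule $N$
without $L[z]$-torsion. Let $d$ be its dimension. We compare two estimates for
the coadjoint orbits which meet the ``support'' of $N$ in $\g^*$.

The first is geometric. By a tilting argument (section \ref{sec_tilt}), the
asymptotic joint eigenvalues of $\g$ in characteristic zero are values
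$\xi(\infty)$ of Higgs fields $\xi\in\Sing(\pi)$ at a point of $X_C$. We prove
that if $\xi$ is nilpotent, then the transcendence degree of $\xi(\infty)$ is
at most half the dimension of its orbit (proposition \ref{laumon}). This is an
analogue of Laumon's theorem on the global nilpotent cone \cite{Lau}. It shows
that the support of $N$ meets orbits of dimension at least $2d$.

The second is analytic. Using the Quillen lemma of Ardakov--Wadsley \cite{AW},
we find a polynomial $f\ne0$ such that the support of $N/f(z)N$ still meets
such orbits. A local Bernstein inequality (proposition \ref{bernstein}) then
gives $\dim N/f(z)N\ge d$. This is absurd, as $f(z)$ is injective on $N$.

\subsection{Congruences and families}

Nilpotent representations form a Serre subcategory (proposition \ref{serre}).
So the theorem has the following immediate consequence.

\begin{cor}\label{congruence}
Let $\Pi$ and $\Pi'$ be admissible Banach representations, with $\Pi$
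$Z(\g)$-finite. If the reduction of $\Pi'$ has a finite filtration by
subquotients of the reduction of $\Pi$, then $\Pi'$ is $Z(\g)$-finite.
\end{cor}

Now let $(R,\mm)$ be a complete local noetherian $\OO$-algebra with residue
field $k$, let $M$ be a finitely generated $R[\![K]\!]$-module, and put
$\Pi=\Hom^{\mathrm{cont}}_{\OO}(M,L)$. As in \cite{DPS}, we view $\Pi$ as a
family of admissible representations $\Pi[\mm_x]$, indexed by the maximal
ideals $\mm_x$ of $R[1/p]$.

\begin{thm}\label{families}
\begin{itemize}
\item[(a)] If the dual of $M/\mm M$ is nilpotent, then every $\Pi[\mm_x]$ is
$Z(\g)$-finite.
\item[(b)] Suppose that $M$ is flat over $R$ and that $\Pi[\mm_x]$ is
$Z(\g)$-finite for one $x$. Then this holds for all $x$. Moreover, for every
affinoid $\Sp A$ in the standard covering of $(\Spf R)^{\mathrm{rig}}$, the
algebra $A\otimes_LZ(\g)$ acts on
$(A\wtimes D(K,L))\wtimes_{R[\![K]\!]}M$ through a finite $A$-algebra.
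\end{itemize}
\end{thm}

Here $D(K,L)$ is the distribution algebra. So in a flat family a single point
replaces the dense set of points used in \cite{DPS}, and the infinitesimal
characters automatically vary analytically on a finite cover. Unlike
\cite{DPS}, we obtain no formula for them.

\begin{cor}\label{global}
Let $\widetilde H_i$ and $\widetilde H^i$ be the completed homology and
cohomology of a connected reductive group over $\Q$, in any degree $i$. Let
$\mm$ be an open maximal ideal of the Hecke algebra, with residue field $k$. If
the dual of $\widetilde H_i/\mm\widetilde H_i$ is nilpotent, then
$\widetilde H^i[1/p][\mm_x]$ is $Z(\g)$-finite for every system of Hecke
eigenvalues $x$ lifting $\mm$, with values in a finite extension of $L$.
\end{cor}

This needs no Galois representations, no vanishing of cohomology and no
noetherian hypothesis on the Hecke algebra. It reduces the finiteness predicted
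by the conjecture of \cite{DPS} to a property of one mod $p$ representation. We
do not prove that property here.

\subsection{Dimension and infinitesimal characters}

Write $\dim\Pi$ for the Gelfand--Kirillov dimension. For a Higgs field $\xi$,
let $2d(\xi)$ be the dimension of the coadjoint orbit of its value at the
generic point of $X_C$.

\begin{thm}\label{dimension}
Let $\Pi\neq0$ be as in theorem \ref{main}.
\begin{itemize}
\item[(a)] If $\xi\in\Sing(\pi)$ is not nilpotent, then $\dim\Pi\ge d(\xi)+1$.
\item[(b)] If $\pi$ is nilpotent, then $\dim\Pi=\max_{\xi\in\Sing(\pi)}d(\xi)$.
\end{itemize}
\end{thm}

Part (b) is a by-product of the method. It bounds $\dim\Pi$ by the dimension of
the flag variety, as asked in \cite[Rem.~6.2]{DPS2}. Part (a) gives a numerical
criterion for finiteness.

\begin{cor}\label{small}
\begin{itemize}
\item[(a)] Suppose that $\g=\bigoplus_j\g_j$, where $\g_j$ is absolutely simple
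over a finite extension $F_j$ of $\Qp$, with dual Coxeter number $h_j^\vee$. If
$\dim\Pi\le\min_j[F_j:\Qp](h_j^\vee-1)$, then $\Pi$ is $Z(\g)$-finite.
\item[(b)] Let $F/\Qp$ be finite. An admissible Banach representation of
$\GL_2(F)$, or of its non-split inner form, with a central character is
$Z(\g)$-finite if and only if its dimension is at most $[F:\Qp]$.
\end{itemize}
\end{cor}

The ``if'' in (b) is a converse to the main theorem of \cite{Sor}.

\subsection{Overview of sections}

In section \ref{sec_Iw} we collect facts on Iwasawa modules and their analytic
completions.

In section \ref{sec_SS} we define the singular support, and in section
\ref{sec_tilt} we relate it to the action of $\g$ on a lift to characteristic
zero.

Sections \ref{sec_Higgs} and \ref{sec_Bern} contain the geometric and the
analytic estimate. They are independent of each other.

In section \ref{sec_main} we prove theorems \ref{main} and \ref{dimension}, and
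in section \ref{sec_appl} the remaining statements.

\section{Iwasawa modules and distribution algebras}\label{sec_Iw}

We normalise $|p|=1/p$. Choose a lattice $\LL\subset\g$ with
$[\LL,\LL]\subset p^3\LL$, so small that $K=\exp(\LL)$ is a uniform open
subgroup of the group under consideration. Put $K_a=\exp(p^a\LL)$. The
Campbell--Hausdorff formula gives
\begin{equation}\label{BCH}
\exp(Y)\exp(Y')\equiv\exp(Y+Y')\pmod{K_{2a+2}},\qquad Y,Y'\in p^a\LL.
\end{equation}
Let $Y_1,\dots,Y_n$ be a basis of $\LL$ and let $b_i=\exp(Y_i)-1$. Put
$\Lambda=\OO[\![K]\!]$ and $\Lbar=k[\![K]\!]$, and let $\nn$ be the maximal
ideal of $\Lbar$. Then $\gr_{\nn}\Lbar=k[T_1,\dots,T_n]$, where $T_i$ is the
symbol of $b_i$, and $g-1\in\nn^{p^a}$ for $g\in K_a$. When we substitute
non-commuting elements in a polynomial, we use ordered monomials.

\subsection{Distribution algebras}

For $s\in p^{\Q}$ with $1/p<s<1$, let $D_s$ be the completion of
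$\Lambda[1/p]$ for the norm
$\|\sum c_\alpha b^\alpha\|_s=\sup|c_\alpha|s^{|\alpha|}$. We recall from
\cite[\S4]{ST} that this norm is multiplicative, that
$\gr D_s=k[\bar\varpi^{\pm1}][T_1,\dots,T_n]$, that $D_s$ is noetherian, and
that $D(K,L)=\varprojlim D_s$. The Lie algebra embeds by $Y_i=\log(1+b_i)$. The
binomial formula gives
\begin{equation}\label{binomial}
\|g-1\|_s\le\max_{0\le i\le a}p^{i-a}s^{p^i},\qquad g\in K_a.
\end{equation}

A finitely generated $D_s$-module $Q$ is a Banach space, and its submodules are
closed. We give $Q$ a norm by writing it as a subquotient of some $D_s^a$. Then
$\widetilde Q=\gr Q/(\bar\varpi-1)$ is a finitely generated $k[T]$-module, and
we let $\dim Q$ be its Krull dimension. The dimension and the top-dimensional
cycle of $\widetilde Q$ are independent of the choice, and the cycle is
additive in exact sequences (see \cite{LvO}). Hence
\begin{equation}\label{drop}
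\dim Q/uQ<\dim Q\quad\text{if $u$ is an injective endomorphism of $Q\ne0$.}
\end{equation}

\begin{lem}\label{approx}
Let $s<s'$. Let $Q'$ and $Q$ be finitely generated over $D_{s'}$ and $D_s$,
with $\dim Q'\le d$, and let $j:Q'\to Q$ be $D_{s'}$-linear. Fix $\kappa>0$.
For every $l\ge1$ there is a continuous $L$-linear map $j':Q'\to Q$ of rank
$O(l^d)$ with $\|j-j'\|\le\kappa^l$.
\end{lem}

\begin{proof}
Write $Q'$ as a quotient of $D_{s'}^a$, with basis $(e_i)$. Choose a $k$-basis
of $\widetilde Q'$ consisting of monomials $T^\alpha e_i$. It has $O(l^d)$
elements of degree at most $l$. The corresponding $b^\alpha e_i$ form an
orthogonal basis of $Q'$. They have norm $s'^{|\alpha|}$, and their images have
norm $O(s^{|\alpha|})$. So it suffices to truncate $j$ in degree a fixed
multiple of $l$.
\end{proof}

\subsection{Monomial bases}

Let $(R,\mm)$ be as in the introduction. Let $M$ be an $R[\![K]\!]$-module,
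flat over $R$, with generators $e_1,\dots,e_a$ and module of relations
$\mathcal R\subset R[\![K]\!]^a$. Put $\Mbar=M/\mm M$. Let $R\to A$ be a
homomorphism of $\OO$-algebras to an affinoid algebra, with a Banach norm such
that $|R|\le1$ and $\sup|\mm|<1$. Let $M_{A,s}$ be the quotient of
$(A\wtimes D_s)^a$ by the closed submodule generated by $\mathcal R$. The next
lemma is a variant of arguments in \cite[\S4]{ST} and \cite{Sor}.

\begin{lem}\label{basis}
There are $s_0<1$ and a set $\Sigma$ of monomials $b^\alpha e_i$, whose symbols
form a $k$-basis of $\gr_{\nn}\Mbar$, such that
$M=\prod_{\sigma\in\Sigma}R\sigma$ and, for $s\ge s_0$,
\[M_{A,s}=\Bigl\{\sum_\sigma c_\sigma\sigma: c_\sigma\in A,\
|c_\sigma|s^{\deg\sigma}\to0\Bigr\},\]
with norm $\sup|c_\sigma|s^{\deg\sigma}$.
\end{lem}

\begin{proof}
By flatness $\overline{\mathcal R}=\mathcal R/\mm\mathcal R$ is a submodule of
$\Lbar^a$. Choose finitely many $\rho_j\in\mathcal R$ such that the symbols of
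their reductions generate $\gr\overline{\mathcal R}$, and let $d_j$ be the
degrees of these symbols. Choose a set $\Sigma'$ of products $b^\alpha\rho_j$
whose symbols form a $k$-basis of $\gr\overline{\mathcal R}$. Complete it to a
basis of $k[T]^a$ by a set $\Sigma$ of monomials. By Nakayama's lemma
$\Sigma\cup\Sigma'$ is a topological $R$-basis of $R[\![K]\!]^a$, and $\Sigma'$
is one of $\mathcal R$.

Write $\rho_j=\rho_j^0+\rho_j^1$, where $\rho_j^0\in\Lambda^a$ and $\rho_j^1$
has coefficients in $\mm$. Take $s_0$ with $s_0^{d_j}>\sup|\mm|$ for all $j$.
For $s\ge s_0$ the symbol of $\rho_j^0$ in $\gr D_s^a$ equals the symbol of its
reduction. So $\Sigma$ and the chosen $b^\alpha\rho_j^0$ form an orthogonal
basis of $D_s^a$, and hence of $(A\wtimes D_s)^a$. Since
$\|\rho_j^1\|<\|\rho_j^0\|$, the same is true of $\Sigma\cup\Sigma'$. Finally,
the closed submodule generated by $\mathcal R$ is the closed $A$-span of
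$\Sigma'$.
\end{proof}

Until section \ref{sec_appl} we take $R=\OO$ and $A=L$, and $M$ is the
$\OO$-dual of a $K$-stable unit ball in $\Pi$. Thus $\Mbar$ is the dual of
$\pi$. We write $M_s=M_{L,s}=D_s\otimes_\Lambda M$, always with $s\ge s_0$. By
\cite[Thm.~7.1]{ST} the reflexive space $\Pi^{\la}$ has dual
$D(K,L)\otimes_\Lambda M=\varprojlim M_s$. Passing to the dual changes the
action of $Z(\g)$ by the antipode, which affects none of our statements. The
lemma shows that
\begin{equation}\label{injective}
M_{s'}\to M_s\text{ is injective for }s'\ge s,\qquad
\dim M_s=\dim\gr\Mbar=\dim\Pi.
\end{equation}

For any finitely generated $\Lbar$-module $\Mbar$ and $\lambda\in\Lbar$, put
\[\ord(\lambda)=\sup\{j:\lambda\nn^i\Mbar\subset\nn^{i+j}\Mbar
\text{ for all }i\ge0\}\in[0,\infty].\]

\begin{lem}\label{norm_ord}
Let $\lambda\in\Lambda$ have reduction $\bar\lambda$. If $s^2\ge s_0$, its
operator norm on $M_s$ satisfies
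\[s^{\ord\bar\lambda}\le\|\lambda\|_{M_s}\le
\max(s^{\ord\bar\lambda},|\varpi|^{1/2}).\]
\end{lem}

\begin{proof}
Write $\lambda\sigma=\sum c_{\sigma\sigma'}\sigma'$ with
$c_{\sigma\sigma'}\in\OO$. The norm is the supremum of the numbers
$|c|s^\Delta$, where $c=c_{\sigma\sigma'}$ and $\Delta=\deg\sigma'-\deg\sigma$.
The unit entries contribute $s^{\ord\bar\lambda}$. As $\lambda$ has norm at
most $1$ on $M_{s^2}$, we have $|c|s^{2\Delta}\le1$. So the other entries
satisfy $|c|s^\Delta\le|c|^{1/2}\le|\varpi|^{1/2}$.
\end{proof}

\section{The singular support}\label{sec_SS}

In this section $\Mbar$ is any finitely generated $\Lbar$-module, and $\pi$ is
its dual.

\subsection{Asymptotic orders}

Let $\Fp[\g]$ be the group algebra of the abstract additive group $\g$, with
basis $(e^Y)_{Y\in\g}$. It is a perfect ring. For $f=\sum c_Ye^Y$ and $m$ large
put
\[f_m=\sum c_Y\exp(p^mY)\in\Lbar,\qquad
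w(f)=\liminf_{m\to\infty}p^{-m}\ord(f_m)\in[0,\infty].\]
If $f$ and $g$ are supported on $p^{-c}\LL$, then $f_m,g_m\in k[\![K_{m-c}]\!]$,
and \eqref{BCH} gives
\begin{equation}\label{almost}
(fg)_m\equiv f_mg_m\pmod{\nn^{p^{2(m-c)}}}.
\end{equation}
Moreover $(f^p)_m=f_{m+1}$, so $w(f^p)=pw(f)$.

The space $k[\![K_a]\!]\cap\nn^i$ is topologically spanned by monomials in the
$b_j^{p^a}$. So \eqref{BCH} and the Leibniz rule give
\begin{equation}\label{commutator}
[x,x']\in\nn^{i+p^{2a}}\quad\text{for }x\in k[\![K_a]\!],\
x'\in k[\![K_a]\!]\cap\nn^i.
\end{equation}

\begin{lem}\label{ord0}
The function $w$ is unchanged if $\ord(\lambda)$ is replaced by
$\ord_0(\lambda)=\sup\{j:\lambda\Mbar\subset\nn^j\Mbar\}$.
\end{lem}

\begin{proof}
Let $a=\lfloor2m/3\rfloor$. The space $\nn^i\Mbar$ lies in the closed span of
the $\beta v$, where $v\in\Mbar$ and $\beta$ is a monomial in the $b_j^{p^a}$
belonging to $\nn^{i-np^a}$. Since $f_m\beta v=\beta f_mv+[f_m,\beta]v$, we get
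from \eqref{commutator}
\[\ord_0(f_m)\ge\ord(f_m)\ge\min(\ord_0(f_m),p^{2a})-np^a.\]
Divide by $p^m$ and let $m\to\infty$.
\end{proof}

\begin{lem}\label{powers}
If $w(f)<\infty$, then for all large $m$ we have $\ord(f_m^j)\le jp^mw(f)$ for
every $j\ge1$.
\end{lem}

\begin{proof}
Let $x_0,x_0'\in k[\![K_a]\!]$ be congruent modulo $\nn^{p^{2a}}$. We claim
that their $p^i$-th powers $x,x'$ are congruent modulo $\nn^{p^{2a+i}}$. Assume
this for $i$ and put $\delta=x'-x$. By \eqref{commutator} the operators
$\ad x=(\ad x_0)^{p^i}$ and $\ad x'$ raise degrees in $k[\![K_a]\!]$ by
$p^{2a+i}$, and hence so does $\ad\delta$. By Jacobson's formula
$x'^p-x^p-\delta^p$ is a linear combination of elements obtained by applying
$p-1$ operators $\ad x$ or $\ad\delta$ to $\delta$. This proves the claim for
$i+1$.

By \eqref{almost} the claim applies to $f_{l+1}$ and $f_l^p$, with $a=l-c$.
Summing over $m\le l<m'$, we obtain
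\[f_{m'}\equiv f_m^{p^{m'-m}}\pmod{\nn^{p^{m'+m-2c-1}}}.\]
Letting $m'\to\infty$ gives
$w(f)\ge\min(j^{-1}p^{-m}\ord(f_m^j),\,p^{m-2c-1})$. For large $m$ the second
term exceeds $w(f)$.
\end{proof}

\subsection{Higgs fields}\label{sec_FF}

Let $C$ be a complete algebraically closed non-archimedean field of
characteristic $p$. We recall some facts from \cite{FF}. The curve $X_C$ is a
geometrically integral Dedekind scheme over $\Qp$, whose Picard group is freely
generated by $\OO(1)$. We have $H^0(X_C,\OO(q))=B_C^{\varphi=p^q}$. This is a
Banach space for the Gauss norm of $B_C$, which extends
$|\sum p^i[a_i]|=\max p^{-i}|a_i|$. The map $a\mapsto\log[a]$ is an isomorphism
from $1+\mm_C$ onto $H^0(X_C,\OO(1))$.

\begin{defi}\label{def_SS}
A $C$-point of the singular support $\Sing(\Mbar)=\Sing(\pi)$ is a ring
homomorphism $\xi:\Fp[\g]\to C$ for which there is $r\in(0,1)$ with
\[|\xi(f)|\le r^{w(f)}\qquad\text{for all }f\in\Fp[\g].\]
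\end{defi}

We have $w(e^Y-1)\ge p^j$ for $Y\in p^j\LL$ and $j\in\Z$. So $Y\mapsto\xi(e^Y)$
is a continuous character with values in $1+\mm_C$, and
$Y\mapsto\log[\xi(e^Y)]$ is $\Qp$-linear. We regard it as a section of
$\g^*\otimes\OO(1)$, again written $\xi$. A homogeneous $\Phi\in\Sym(\g)$ of
degree $q$ gives $\Phi(\xi)\in H^0(X_C,\OO(q))$.

\begin{defi}
A section $\xi$ is nilpotent if $P(\xi)=0$ for all homogeneous invariant
$P\in\Sym(\g)$ of positive degree. We call $\Mbar$ and $\pi$ nilpotent if all
points of $\Sing(\Mbar)$, over all $C$, are nilpotent.
\end{defi}

\begin{prop}\label{serre}
The singular support is unchanged by shrinking $K$ or enlarging $k$. If
$0\to\Mbar'\to\Mbar\to\Mbar''\to0$ is exact, then
$\Sing(\Mbar)=\Sing(\Mbar')\cup\Sing(\Mbar'')$.
\end{prop}

\begin{proof}
We compute $w$ with $\ord_0$. Enlarging $k$ does not change it. If
$K_a\subset K'\subset K$, and $\nn'$ is the maximal ideal for $K'$, then
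$\nn^{p^a(j+n)}\Mbar\subset\nn'^j\Mbar\subset\nn^j\Mbar$. So shrinking $K$
changes $w$ by a bounded factor.

Let $w'$ and $w''$ be the functions attached to $\Mbar'$ and $\Mbar''$. Clearly
$w''\ge w$, and $w'\ge w$ by the Artin--Rees lemma. This gives one inclusion.
If $g_m\Mbar''\subset\nn^j\Mbar''$ and $f_m\Mbar'\subset\nn^j\Mbar'$, then
$f_mg_m\Mbar\subset\nn^j\Mbar$. Hence $w(fg)\ge\min(w'(f),w''(g))$.

Now suppose that $|\xi|\le r^w$. Then $|\xi(f)\xi(g)|\le r$ whenever
$w'(f)\ge1$ and $w''(g)\ge1$. So for one of the two functions, say $w'$, the
inequality $w'(f)\ge1$ implies $|\xi(f)|\le r^{1/2}$. Applying this to the
$f^{p^j}$ with $j\in\Z$ gives $|\xi(f)|\le r^{w'(f)/2p}$ for all $f$.
\end{proof}

The reductions of two commensurable lattices have finite filtrations with the
same graded pieces, up to order. Hence the singular support of the reduction of
$\Pi$ depends neither on the unit ball nor on $L$.

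\section{Passing to characteristic zero}\label{sec_tilt}

We return to the module $M$ attached to $\Pi$. Let $\mathcal I$ be the set of
$r\in p^{\Q}$ with
\[p^{-p/(p-1)}<r<p^{-1/(p-1)}.\]
For $r\in\mathcal I$ put $r_m=r^{1/p^m}$. The sequence $(p^lr^{p^l})_{l\in\Z}$
increases strictly up to $l=0$ and then decreases strictly. This has two
consequences in $D_{r_m}$. First, for $0\le c\le m$ the element
$\exp(p^{m-c}Y_i)-1$ has symbol $T_i^{p^{m-c}}$. Second, $p^mY_i$ has norm $r$
and symbol $T_i^{p^m}$. Also \eqref{binomial} gives, for fixed $c$,
\begin{equation}\label{small_comm}
\sup_{g\in K_{2m-c}}\|g-1\|_{r_m}\le p^{c-m}.
\end{equation}

Let $\mathcal E_r$ be the algebra of bounded sequences of operators on the
spaces $M_{r_m}$, for $m$ large, modulo the sequences tending to $0$. It is a
Banach algebra for the upper limit of the operator norms. For
$\lambda\in\Zp[\g]$ define $\lambda_m\in\Lambda$ as before. By \eqref{BCH} and
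\eqref{small_comm}, the map $\lambda\mapsto(\lambda_m)_m$ is a ring
homomorphism to the unit ball of $\mathcal E_r$. It extends to the $p$-adic
completion of $\Zp[\g]$, which is the ring of Witt vectors $W(\Fp[\g])$.

Let $\mathcal B_r\subset\mathcal E_r$ be the closed $L$-subalgebra generated by
the image. It is commutative. Since $\|e^{Y_i}-1\|\le r$, it contains
\[\ell_i=\log e^{Y_i}=(p^mY_i)_m.\]

\begin{lem}\label{teich}
The Teichm\"uller lift of $f\in\Fp[\g]$ satisfies $\|[f]\|\le r^{w(f)}$ in
$\mathcal E_r$.
\end{lem}

\begin{proof}
By lemma \ref{norm_ord} any lift of $f$ has norm at most
$\max(r^{w(f)},|\varpi|^{1/2})$. As $[f]=[f^{1/p^j}]^{p^j}$, we get
$\|[f]\|\le\max(r^{w(f)},|\varpi|^{p^j/2})$ for all $j$.
\end{proof}

Let $C^\sharp$ be a complete algebraically closed extension of $\Cp$, with tilt
$C$. It is the residue field of a point $\infty\in X_C$, and Fontaine's map
$\theta$ trivialises the fibre of $\OO(1)$ there. So a Higgs field has a value
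$\xi(\infty)\in\g^*\otimes C^\sharp$, whose coordinates are
$\log\xi(e^{Y_i})^\sharp$.

\begin{prop}\label{points}
Let $\psi:\mathcal B_r\to C^\sharp$ be a continuous homomorphism of
$\Qp$-algebras. There is a $C$-point $\xi$ of $\Sing(\Mbar)$ such that
$\xi(\infty)$ has coordinates $\psi(\ell_i)$.
\end{prop}

\begin{proof}
The induced map $W(\Fp[\g])\to\OO_{C^\sharp}$ corresponds to a ring
homomorphism $\xi:\Fp[\g]\to\OO_C$ with $\xi(f)^\sharp=\psi([f])$. By lemma
\ref{teich} we have $|\xi(f)|\le r^{w(f)}$.
\end{proof}

In the other direction, points of the singular support give lower bounds for
spectral radii on the individual spaces $M_{r_m}$.

\begin{prop}\label{radius}
Let $\Phi\in\Sym(\LL)$ be homogeneous, with $\Phi(\xi)\ne0$ for some
$\xi\in\Sing(\Mbar)$. There are $r\in\mathcal I$ and $\kappa>0$ such that, for
all large $m$, the operator $\Phi(p^mY_1,\dots,p^mY_n)$ has spectral radius at
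least $\kappa$ on $M_{r_m}$.
\end{prop}

\begin{proof}
Composing $\xi$ with Frobenius multiplies the Higgs field by $p$. So we may
assume that $|\xi|\le r^w$ for all $r\in\mathcal I$. Let $\kappa_0>0$ be the
Gauss norm of $\Phi(\xi)$. Truncate the logarithms in
$\Phi(\log e^{Y_1},\dots,\log e^{Y_n})$ to obtain $\Phi'\in\Qp[\g]$. If we
truncate late enough, then $\|\Phi'-\Phi(\ell)\|<\kappa_0$ in every
$\mathcal E_r$, and the image of $\Phi'$ in $B_C$ has norm $\kappa_0$. Writing
$\Phi'=\sum_{i\gg-\infty}p^i[f^{(i)}]$, we get
\[\kappa_0=\max_ip^{-i}|\xi(f^{(i)})|\le\max_ip^{-i}r^{w(f^{(i)})}=:\kappa.\]
For all but finitely many $r$ the last maximum is attained at a single index
$i$. Fix such $r$ and $i$, and put $f=f^{(i)}$. Let $\lambda\in\Zp[\g]$ be a
lift of $f$ close enough to $[f]$. Then $\|\Phi(\ell)-p^i\lambda\|<\kappa$ by
lemma \ref{teich}.

Put $x=\Phi(p^mY)$ and $x'=p^i\lambda_m-x$. There is $\kappa'<\kappa$ such that
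$x'$ has norm at most $\kappa'$ on $M_{r_m}$ for large $m$. By lemmas
\ref{norm_ord} and \ref{powers}, $x+x'$ has spectral radius at least $\kappa$
for large $m$.

Both $x$ and $x'$ lie in the closure of $L[K_{m-c}]$ in $D_{r_m}$, for a fixed
$c\ge0$, and their norms there are bounded independently of $m$. The monomials
in the elements $\exp(p^{m-c}Y_j)-1$ form an orthogonal basis of this closure.
These elements have norm $r^{p^{-c}}$, and their commutators tend to $0$ by
\eqref{small_comm}. So $\ad x$ tends to $0$ in norm on this closure. Hence for
large $m$
\[\|(\ad x)^jx'\|_{M_{r_m}}\le\kappa'^{\,j+1}\qquad\text{for all }j\ge0.\]

Suppose that $x$ has spectral radius less than $\kappa$. Increasing $\kappa'$,
we may assume that it is less than $\kappa'$. Then
$|v|'=\sup_j\kappa'^{-j}|x^jv|$ is an equivalent norm on $M_{r_m}$. For this
norm $x$ has norm at most $\kappa'$, and so does $x'$, because
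$x^jx'=\sum_l\binom jl((\ad x)^lx')x^{j-l}$. This contradicts the lower bound
for $x+x'$.
\end{proof}

\section{Nilpotent Higgs fields}\label{sec_Higgs}

We need two more facts about the curve. Every vector bundle is a direct sum of
bundles $\OO(\lambda)$ \cite{FF}. So slopes are unchanged by enlarging $C$, and
a bundle with no positive slope has a finite dimensional $\Qp$-space of
sections. Secondly, the cohomology groups of coherent sheaves are the points of
Banach--Colmez spaces \cite{Col,LB}. They are therefore $\Qp$-Banach spaces,
with continuous long exact sequences. In particular a map of coherent sheaves
induces a map with closed image on $H^0$.

\begin{prop}\label{laumon}
Let $C^\sharp$ be a complete algebraically closed extension of $\Cp$, with tilt
$C$. Let $\xi\in H^0(X_C,\g^*\otimes\OO(1))$ be nilpotent, and let
$\eta=\xi(\infty)$ have coordinates $\eta_1,\dots,\eta_n$ and coadjoint orbit
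$O'$. There is $I\subset\{1,\dots,n\}$ with $|I|\le\frac12\dim O'$ such that
all $\eta_j$ lie in the completed algebraic closure of $\Cp(\eta_i:i\in I)$ in
$C^\sharp$.
\end{prop}

The proof occupies this section. We bound the tangent space at $\xi$ of a space
of nilpotent Higgs fields, and then show that $\xi$ becomes rigid once enough
coordinates are fixed.

\subsection{The tangent bundle}

As $X_C$ is geometrically integral, the generic value of $\xi$ lies in a
nilpotent orbit $O$ defined over $\Qp$. Identify $\g^*$ with $\g$ by an
invariant form. The Jacobson--Morozov theorem attaches to $e\in O$ a grading of
$\g$. The parabolic subgroup $\mathsf P_e$ with Lie algebra $\g_{\ge0}$ depends
only on $e$, and $\mathsf P_e\cdot e$ is open in $\g_{\ge2}$ (see \cite{CM}).
Let $\mathcal P$ be the variety of conjugates of $\mathsf P_e$. The closure of
the graph of $e\mapsto\mathsf P_e$ is the smooth variety
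\[Z=G\times^{\mathsf P_e}\g_{\ge2}\subset T^*\mathcal P\subset
\mathcal P\times\g^*,\]
which is defined over $\Qp$. The projection $\mu:Z\to\g^*$ is projective, and
it is an isomorphism over $O$. The canonical $2$-form on $T^*\mathcal P$
restricts to an exact form $\omega$ on $Z$, of weight one for scaling.

Since $\mathcal P$ is proper, $\xi$ lifts to a section $\mathbf x$ of the twist
of $Z$ by $\OO(1)$. Let $\FF$ be the pullback by $\mathbf x$ of the relative
tangent bundle. We have maps
\[d\mu:\FF\hookrightarrow\g^*\otimes\OO(1),\qquad
\omega:\textstyle\bigwedge^2\FF\to\OO(1).\]
The first is injective because it is so generically.

Let $S$ be the smallest $G$-stable closed subvariety of $Z_{\Cp}$ containing
the point $\mathbf x(\infty)\in Z(C^\sharp)$. This point lies in every
non-empty $G$-stable open subset of $S$. In particular it lies in the smooth
locus $S^\circ$ of $S\cap\mu^{-1}(O')$.

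\begin{lem}\label{KKS}
On $S^\circ$ the form $\omega$ is the pullback of a symplectic form on $O'$.
\end{lem}

\begin{proof}
The equivariant map $S^\circ\to O'$ is smooth, and its fibres have projective
closures in $Z$. A primitive of $\omega$ gives a regular $1$-form on a
resolution of such a closure, and this $1$-form is closed. So the fibres are
isotropic. Every tangent vector to $S^\circ$ is the sum of one tangent to the
fibre and one of the form $Y\cdot x$ with $Y\in\g$. As $\mu$ is the moment map,
$\omega(Y\cdot x,\delta)=\pm\langle d\mu(\delta),Y\rangle$. Hence $\omega$ is
the pullback of the Kirillov--Kostant form, up to sign.
\end{proof}

For $I\subset\{1,\dots,n\}$, let $\FF_I\subset\FF$ be the sheaf of sections
whose value $\delta$ at $\infty$ is tangent to $S$ and satisfies
$d\mu(\delta)_i=0$ for all $i\in I$.

\begin{lem}\label{slopes}
There is $I$ with $|I|\le\frac12\dim O'$ such that $\FF_I$ has no positive
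slope.
\end{lem}

\begin{proof}
We use the following remark twice. A subsheaf of $\g^*\otimes\OO(1)$ whose
sections vanish at $\infty$ embeds in a trivial bundle, and so has degree at
most $0$.

We first show that every subsheaf $\GG\subset\FF_\emptyset$ has degree at most
$\frac12\dim O'$. Let $\GG_0\subset\GG$ be the radical of $\omega$ on $\GG$,
and let $2a$ be the rank of the bundle $\GG/\GG_0$. Let $U_0\subset U$ be the
images in $T_\eta O'$ of the fibres of $\GG_0$ and $\GG$ at $\infty$. Let $2a'$
be the rank of the symplectic form on $U$. By lemma \ref{KKS}, $U_0$ lies in
the radical of $U$, and $\omega$ has rank $2a'$ on the fibre of $\GG$ at
$\infty$.

The remark applied to the kernel of $\GG_0\to U_0$ gives
$\deg\GG_0\le\dim U_0$. The Pfaffian of $\omega$ is a non-zero map
$\det(\GG/\GG_0)\to\OO(a)$ which vanishes at $\infty$ to order at least $a-a'$.
So $\deg\GG/\GG_0\le a'$. Finally $U$ contains an isotropic subspace of
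dimension $\dim U_0+a'$. Hence
\[\deg\GG\le\dim U_0+a'\le\tfrac12\dim O'.\]

Now let $\delta(I)\ge0$ be the largest degree of a subsheaf of $\FF_I$. It is
the degree of the positive part $\GG$ of the Harder--Narasimhan filtration, and
every subsheaf of this degree contains $\GG$. If $\GG\ne0$, then by the remark
some coordinate $i$ is non-zero on $\GG$ at $\infty$. Then
$\GG\not\subset\FF_{I\cup\{i\}}$, so $\delta(I\cup\{i\})<\delta(I)$. Starting
from $I=\emptyset$, we reach $\delta(I)=0$ in at most $\frac12\dim O'$ steps.
\end{proof}

\subsection{Rigidity}

\begin{proof}[Proof of proposition \ref{laumon}]
Take $I$ as in lemma \ref{slopes}. Let $C_1^\sharp$ be the completed algebraic
closure of $\Cp(\eta_i:i\in I)$ in $C^\sharp$, and let $C_1\subset C$ be its
tilt. Write the coordinates of $\xi$ as $\log[a_j]$ with $a_j\in1+\mm_C$. It
suffices to show that $a_j\in C_1$, since $\eta_j=\log a_j^\sharp$.

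As $C_1$ is algebraically closed, the tensor norm on $C\wtimes_{C_1}C$ is
multiplicative \cite[\S3]{Poi}. So this ring has no non-trivial idempotents,
and its Berkovich spectrum $\mathcal Y$ is connected \cite[\S7.4]{Ber}. Choose
a complete algebraically closed extension $\Omega$ of $C$ which receives the
residue fields of all $y\in\mathcal Y$, linearly over the first factor $C$. The
second factor then gives a $C_1$-embedding $\iota_y:C\to\Omega$ for each $y$.

Embed $\mathcal P$ in $\mathbb P^a$ over $\Qp$. Then $\mathbf x$ is represented
by a section $\widehat{\mathbf x}=(v,\xi)$ of
\[\mathcal V=\OO(q)^{a+1}\oplus(\g^*\otimes\OO(1))\]
for some $q$, with $v$ nowhere zero. It satisfies three finite sets of
equations:
\begin{itemize}
\item generators of the bihomogeneous ideal of $Z$, defined over $\Qp$;
\item at $\infty$, generators of the ideal of the cone over $S$, defined over
$\Cp$;
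\item at $\infty$, the equations $\xi(\infty)_i=\eta_i$ for $i\in I$.
\end{itemize}
All of these are defined over $C_1^\sharp$. So they are also satisfied by
$\iota_y(\widehat{\mathbf x})\in H^0(X_\Omega,\mathcal V)$. Put
$\delta_y=\iota_y(\widehat{\mathbf x})-\widehat{\mathbf x}$.

The equations form a continuous polynomial map $\Psi$ from
$H^0(X_\Omega,\mathcal V)$ to a $\Qp$-Banach space. Its derivative $d\Psi$ at
$\widehat{\mathbf x}$ is induced by a map from $\mathcal V$ to a sum of line
bundles and skyscraper sheaves at $\infty$. The kernel of this map of sheaves
is an extension of the pullback of $\FF_I$ by the trivial line bundle spanned
by $(v,0)$. So $\ker d\Psi$ is finite dimensional over $\Qp$. As $d\Psi$ has
closed image, the open mapping theorem gives constants $c,c'\ge1$ with
\[\operatorname{dist}(\delta_y,\ker d\Psi)\le c\,|d\Psi(\delta_y)|
\le c'|\delta_y|^2\qquad\text{whenever }|\delta_y|\le1.\]
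Hence if $|\delta_y|<1/c'$, then $|\delta_y|$ is the norm of an element of
$\ker d\Psi$. There are only countably many such norms.

The function $y\mapsto|\delta_y|$ is continuous. Indeed, approximating the
coordinates of $\widehat{\mathbf x}$ by finite Teichm\"uller sums exhibits it
as a uniform limit of maxima of finitely many functions $p^{-i}|c_i(y)|$, with
$c_i\in C\otimes_{C_1}C$. It vanishes at the point given by the multiplication
map. Its image is an interval, so it vanishes identically. Taking for $y$ the
tensor norm, we get $a_j\otimes1=1\otimes a_j$. Thus $a_j\in C_1$.
\end{proof}

\section{A local Bernstein inequality}\label{sec_Bern}

Fix $r\in\mathcal I$, and enlarge $L$ so that $r=|\tau|$ for a power $\tau$ of
$\varpi$. Given $m$ large, put
\[\hbar=p^m/\tau,\qquad y_i=\hbar Y_i\in D_{r_m}.\]
Then $y_i$ has norm $1$ and symbol $T_i^{p^m}/\bar\tau$. So the monomials
$y^\alpha$ form an orthonormal basis of the closure $\widehat U$ of
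$U(\g)\otimes L$ in $D_{r_m}$, and $D_{r_m}$ is a finite $\widehat U$-module.

For $J\subset\{1,\dots,n\}$ of even cardinality, let $\Pf_J\in\Sym(\LL)$ be the
Pfaffian of the matrix $([Y_i,Y_j])_{i,j\in J}$. A point of $\g^*$ has an orbit
of dimension at least $2d$ if and only if some $\Pf_J$ with $|J|=2d$ is
non-zero at it.

\subsection{Wave packets}

The next definition is our substitute for a point in the support of a module.

\begin{defi}
Let $N$ be a finitely generated $D_{r_m}$-module, let $0\ne\eps\in\OO$, and let
$E/L$ be finite. An $\eps$-packet of $N$ with centre $\eta\in\OO_E^n$ is a
non-zero continuous $U(\g)\otimes L$-linear map $\iota:N\to V$ to a
representation of $\g$ on an $E$-Banach space, such that
$\|y_i-\eta_i\|_V\le|\eps|$ for all $i$, and $Z(\g)$ acts on $V$ through a
character $\chi:Z(\g)\to E$.
\end{defi}

We use the affinoid Quillen lemma \cite[\S8]{AW}. It concerns almost
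commutative affinoid algebras with commutative Gorenstein slice, and we need
the following case. \emph{Let $\mathfrak h$ be a Lie algebra, finite free over
$\OO$, with $[\mathfrak h,\mathfrak h]\subset\varpi\mathfrak h$. Then every
endomorphism of a simple module over the noetherian Banach algebra
$\widehat{U(\mathfrak h)}[1/p]$ is algebraic over $L$.}

\begin{lem}\label{packets}
Let $c,\eps\in\OO$ with $|\hbar|^{1/2}<|\eps|<|c|$. Let $N$ be a finitely
generated $D_{r_m}$-module, and let $\Phi_1,\dots,\Phi_a$ be polynomials over
$\OO$ in $n$ variables. Assume one of the following:
\begin{itemize}
\item[(a)] some $\Phi_j(y)$ has spectral radius at least $|c|$ on $N$;
\item[(b)] there are a polynomial $h$ over $\OO$, a number $\kappa<1$ and
$0\ne v_0\in N$ such that $|h(y)^lv_0|=|v_0|$ for all $l$, and
\[|h(y)v|\le\max\bigl(\kappa|v|,\ |c|^{-1}\max_j|\Phi_j(y)v|\bigr)
\qquad\text{for all }v\in N.\]
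\end{itemize}
Then $N$ has an $\eps$-packet whose centre satisfies $|\Phi_j(\eta)|\ge|c|$ for
some $j$.
\end{lem}

\begin{proof}
We enlarge $N$ so that the $y_i$ become close to commuting operators. Adjoin
central elements $t_1,\dots,t_n$ to $\g\otimes L$. Let $\mathfrak h$ be the
$\OO$-span of the $y_i$ and of the $u_i=(y_i-t_i)/\eps$. Since
$|\hbar|<|\eps|^2$, we have
$[\mathfrak h,\mathfrak h]\subset\varpi\mathfrak h$. Put
$\mathcal A=\widehat{U(\mathfrak h)}[1/p]$. By the Poincar\'e--Birkhoff--Witt
theorem
\[N^\eps:=\mathcal A\wtimes_{\widehat U}N=
\widehat{\bigoplus}_\alpha\,u^\alpha\otimes N.\]
This is a finitely generated $\mathcal A$-module, on which $\mathfrak h$ acts
by operators of norm at most $1$. From $t_iu^\alpha=u^\alpha(y_i-\eps u_i)$ we
see that $t_i$ differs from the componentwise operator $1\otimes y_i$ by an
operator of norm at most $|\eps|$.

We claim that some $\Phi_j(t)$ has spectral radius at least $|c|$ on $N^\eps$.
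In case (a) this holds for $\Phi_j(y)\in\mathcal A$, because $1\otimes N$ is a
$\widehat U$-submodule. The central element $\Phi_j(t)$ differs from it by an
element of norm at most $|\eps|<|c|$, and the claim follows.

In case (b) the inequality holds on $N^\eps$ for the operators $1\otimes y_i$.
So it holds for the $t_i$, with $\kappa$ replaced by
$\max(\kappa,|\eps/c|)<1$. The seminorm $|v|_h=\lim_l|h(t)^lv|$ is non-zero on
$1\otimes v_0$. Applying the inequality to $h(t)^lv$ and letting $l\to\infty$
gives
\[|c|\,|v|_h\le\max_j|\Phi_j(t)v|_h.\]
So for each $l$ some product of $l$ of the commuting operators $\Phi_j(t)$ has
norm at least $|c|^l$. This proves the claim.

Take such a $j$, and let $t_0$ be a further central variable. The module
$N^\eps\langle t_0\rangle/(c-t_0\Phi_j(t))$ is non-zero. Otherwise
$(\Phi_j(t)/c)^l$ would tend to $0$ on each generator of $N^\eps$, and hence in
operator norm. Let $V$ be a simple quotient of this finitely generated
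$\mathcal A\langle t_0\rangle$-module. By Quillen's lemma, the central elements
$t_0,\dots,t_n$ and $Z(\g)$ generate a finite field extension $E$ of $L$ inside
the endomorphism ring of $V$. Give $V$ a quotient norm, and replace it by the
equivalent $E$-norm $\sup_{x\in E^\times}|xv|/|x|$. Then $t_0$ and
$\mathfrak h$ act with norm at most $1$. So the images $\eta_i\in E$ of the
$t_i$ are integral, and they satisfy $\|y_i-\eta_i\|\le|\eps|$ and
$|\Phi_j(\eta)|\ge|c|$. The map $N\to V$ is non-zero, as its image generates
$V$.
\end{proof}

\subsection{The inequality}

The following argument adapts Joseph's proof of Bernstein's inequality for the
Weyl algebra, see \cite[Ch.~8]{KL}. Ardakov and Wadsley \cite{AW} prove global
inequalities of this kind by other means.

\begin{prop}\label{bernstein}
For $i=0,1,2$ let $Q_i$ be a finitely generated $D_{r_{m+i}}$-module, and let
$Q_2\xrightarrow{j_1}Q_1\xrightarrow{j_0}Q_0$ be module homomorphisms with
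dense images. Let $c\in\OO$ and $|\eps|\le|pc|^4$. Suppose that $Q_0$ has an
$\eps$-packet whose centre satisfies $|\Pf_J(\eta)|\ge|c|$, with $|J|=2d$. Then
$\max(\dim Q_1,\dim Q_2)\ge d$.
\end{prop}

\begin{proof}
Let $\iota:Q_0\to V$ be the packet. Extend scalars to $E$. If
$[Y_i,Y_j]=\sum_lc_{ij}^lY_l$, then
\[[Y_i,y_j]=\sum_lc_{ij}^l\eta_l+\sum_lc_{ij}^l(y_l-\eta_l).\]
The matrix of constant terms, for $i,j\in J$, is integral and has determinant
$\Pf_J(\eta)^2$. So there are $Y_i'\in c^{-2}\OO_E\otimes\LL$, for $i\in J$,
such that $[Y_i',y_j]$ has constant term $\delta_{ij}$ for all $j\in J$. Put
$\nabla_i=\ad(p^2c^4Y_i')$ and
\[x_j=\frac{y_j-\eta_j}{p^2c^4}\quad(j\in J),\qquad
x_j=\frac{y_j-\eta_j}{pc^2}\quad(j\notin J).\]
Then $\|x_j\|_V\le p^{-2}$ and, for all $i\in J$ and all $j$,
\begin{equation}\label{CCR}
\nabla_ix_j\in\delta_{ij}+p\OO_E+\sum_lp\OO_Ex_l.
\end{equation}

Let $x^{[\alpha]}\in U(\g)\otimes E$ be the symmetrisation of
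$x^\alpha/\alpha!$, and let $\Gamma$ be the $\OO_E$-span of these elements.
Symmetrisation commutes with the adjoint action. So by \eqref{CCR} the
$\nabla_i$ preserve $\Gamma$, and
\[\nabla^\beta x^{[\alpha]}\equiv x^{[\alpha-\beta]}\pmod{p\Gamma},\]
where the right side is $0$ unless $\beta\le\alpha$. Moreover
$|\alpha|!\,x^{[\alpha]}$ is a sum of words of length $|\alpha|$ in the $x_j$.
Hence $\|x^{[\alpha]}\|_V\le p^{-|\alpha|}$.

By density there is $q\in Q_2$ with $v=\iota j_0j_1(q)\ne0$. Choose an
$E$-linear form $\lambda$ on $V$, of norm $1/|v|$, with $\lambda(v)=1$. For
$l\ge1$ consider the square matrix
\[\bigl(\lambda((\nabla^\beta x^{[\alpha]})v)\bigr)_{\beta,\alpha},\qquad
\alpha,\beta\in\{0,\dots,l-1\}^J.\]
It has size $l^{2d}$ and is congruent to the identity modulo $p$.

We can write $\nabla^\beta x=\sum\pm axa'$, where $a$ and $a'$ are words of
length at most $2dl$ in the $p^2c^4Y_i'$, depending only on $\beta$. So the
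entries of the matrix are
\[\sum\pm\lambda\bigl(a\,\iota\,j_0\,x^{[\alpha]}\,j_1\,a'q\bigr).\]
The operators $a$ on $V$, $x^{[\alpha]}$ on $Q_1$ and $a'$ on $Q_2$ have norm
at most $c_1^l$, for a constant $c_1>1$ independent of $l$. Let
$d'=\max(\dim Q_1,\dim Q_2)$. By lemma \ref{approx} there are maps $j_0'$ and
$j_1'$ of rank $O(l^{d'})$ within $c_1^{-4l}$ of $j_0$ and $j_1$. For large
$l$, substituting them changes each entry by less than $1$, so the new matrix
is still invertible. But its column $\alpha$ is a fixed linear function of
\[j_0'x^{[\alpha]}\in\Hom(\operatorname{im}j_1',\operatorname{im}j_0').\]
Hence $l^{2d}=O(l^{2d'})$, and $d\le d'$.
\end{proof}

\section{Existence of infinitesimal characters}\label{sec_main}

We keep the notation of section \ref{sec_Bern}. Enlarging $L$ affects none of
the conditions in theorems \ref{main} and \ref{dimension}. In theorem
\ref{main} it is clear that (i) implies (ii).

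\subsection{Nilpotent reduction}

Fix any $r\in\mathcal I$. We first turn proposition \ref{laumon} into an
estimate.

\begin{lem}\label{garding}
Suppose that $\Mbar$ is nilpotent, and let $1\le d\le n$. There are
$0\neq c\in\OO$ and $\kappa<1$, and for each $I\subset\{1,\dots,n\}$ of
cardinality $d$ a polynomial $h_I\in\Zp[t_i:i\in I]$, non-zero modulo $p$, such
that for all large $m$ and all $v\in M_{r_m}$
\[|h_I(y)v|\le\max\bigl(\kappa|v|,\
|c|^{-1}\max_{|J|=2d}|\Pf_J(y)v|\bigr).\]
If $d(\xi)<d$ for all $\xi\in\Sing(\Mbar)$, the Pfaffians may be omitted.
\end{lem}

\begin{proof}
It suffices to treat one $I$. Write $y_i$ also for
$\ell_i/\tau\in\mathcal B_r$, which has norm at most $1$. Let $\mathcal B'$ be
the quotient of $\mathcal B_r$ by the closed ideal generated by the $\Pf_J(y)$
with $|J|=2d$. For the last assertion take $\mathcal B'=\mathcal B_r$ instead.

A point of the Berkovich spectrum of $\mathcal B'$ comes from a homomorphism
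$\psi:\mathcal B'\to C^\sharp$. By proposition \ref{points}, the
$\tau\psi(y_i)$ are the coordinates of $\xi(\infty)$ for some
$\xi\in\Sing(\Mbar)$. The orbit of $\xi(\infty)$ has dimension less than $2d$,
and $\xi$ is nilpotent. By proposition \ref{laumon}, the $\psi(y_i)$ lie in a
field whose residue field has transcendence degree less than $d$ over $\Fp$.
So there is $h\in\Zp[t_i:i\in I]$, non-zero modulo $p$, with
$|\psi(h(y))|<1$.

This condition is open and the spectrum is compact. So a finite product of such
polynomials has spectral radius less than $1$ in $\mathcal B'$, and a power
$h_I$ of it has norm less than $1$. That is,
\[\Bigl\|h_I(y)-\sum_Jg_J\Pf_J(y)\Bigr\|<1\quad\text{in }\mathcal E_r\]
for some $g_J\in\mathcal B_r$. The $g_J$ are represented by bounded sequences
of operators, and the lemma follows.
\end{proof}

\begin{lem}\label{generic}
Let $N$ be a finitely generated $D_{r_m}$-module of dimension $d\geq0$. There
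are $0\ne v_0\in N$ and $I$ of cardinality $d$ such that $|h(y)^lv_0|=|v_0|$
for all $l$ and all $h\in\Zp[t_i:i\in I]$ which are non-zero modulo $p$.
\end{lem}

\begin{proof}
Choose $v_0$ whose symbol generates a submodule of dimension $d$ of
$\widetilde N$. Choose $I$ so that the $T_i$ with $i\in I$ are algebraically
independent modulo the annihilator of this submodule. The symbol of $h(y)$ acts
on $\widetilde N$ as a non-zero polynomial in these $T_i$.
\end{proof}

\begin{proof}[Proof of (iii)$\Rightarrow$(i) in theorem \ref{main}]
As $Z(\g)$ is finitely generated, it suffices to show that each $z\in Z(\g)$
satisfies a polynomial equation on $\varprojlim M_s$. Suppose that some $z$
does not. By \eqref{injective} it satisfies none on any $M_{r_m}$.

The $L[z]$-torsion of $M_{r_m}$ is a finitely generated submodule, so it is
killed by one non-zero polynomial. The quotient by it is non-zero and
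torsion-free. It is therefore infinite dimensional over $L$, and has dimension
$d_m\ge1$. Let $d=\limsup d_m$.

Take $c$, $\kappa$ and the $h_I$ from lemma \ref{garding}, and put
$\eps=(pc)^4$. Choose $m$ so large that the estimate of that lemma holds and
$|\hbar|<|\eps|^2$, and such that $d_m=d$ and $d_{m+1},d_{m+2}\le d$. Let
$g\ne0$ be a polynomial such that $g(z)$ kills the torsion of $M_{r_{m+i}}$ for
$i=0,1,2$. The modules $N_i=g(z)M_{r_{m+i}}$ are $L[z]$-torsion-free, of
dimension $d_{m+i}$.

Give $N_0$ the norm induced from $M_{r_m}$. By lemmas \ref{garding} and
\ref{generic}, condition (b) of lemma \ref{packets} holds for $N_0$ and the
Pfaffians. So $N_0$ has an $\eps$-packet, with character $\chi$ say, whose
centre satisfies $|\Pf_J(\eta)|\ge|c|$ for some $J$ with $|J|=2d$.

Let $f$ be the minimal polynomial of $\chi(z)$ over $L$, and put
$Q_i=N_i/f(z)N_i$. The packet factors through $Q_0$. The maps
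$Q_2\to Q_1\to Q_0$ have dense images, as they send generators to generators.
By \eqref{drop} we have $\dim Q_i<d$ for all $i$. This contradicts proposition
\ref{bernstein}.
\end{proof}

\subsection{Non-nilpotent reduction}

\begin{proof}[Proof of (ii)$\Rightarrow$(iii) in theorem \ref{main}, and of
theorem \ref{dimension}(a)]
Let $\xi\in\Sing(\Mbar)$ be not nilpotent. Choose a homogeneous invariant
$P\in\Sym(\LL)$ of degree $e>0$ with $P(\xi)\ne0$. Choose $J$ with
$|J|=2d(\xi)$ and $\Pf_J(\xi)\ne0$. Apply proposition \ref{radius} to
$\Phi=P\Pf_J$. We get $r\in\mathcal I$ and $0\neq c\in\OO$ such that $\Phi(y)$
has spectral radius at least $|c|$ on $M_{r_m}$ for all large $m$.

Put $\eps=e!(pc)^4$. By lemma \ref{packets}(a), for all large $m$ the module
$M_{r_m}$ has an $\eps$-packet whose centre satisfies $|P(\eta)|\ge|c|$ and
$|\Pf_J(\eta)|\ge|c|$. Let $\chi_m$ be its character. Composing the packet with
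a suitable linear form gives a non-zero continuous map $\varprojlim M_s\to E$
which is an eigenvector for $Z(\g)$. So $\chi_m$ occurs in $\Pi$, up to the
antipode.

Let $z\in Z(\g)$ be the symmetrisation of $P$. On the packet, $\hbar^ez$
differs from $P(\eta)$ by an operator of norm at most $|\eps/e!|<|c|$. Hence
\[|\chi_m(z)|\ge|c|\,|\hbar|^{-e}\longrightarrow\infty.\]
So (ii) fails. This completes the proof of theorem \ref{main}.

Let $f$ be the minimal polynomial of $\chi_m(z)$. The $L[z]$-torsion of
$M_{s_0}$ is killed by a fixed polynomial, which is prime to $f$ for large $m$.
Then $f(z)$ is injective on $M_{s_0}$, and so on every $M_s$ by
\eqref{injective}. Proposition \ref{bernstein}, applied to the modules
$M_{r_{m+i}}/f(z)M_{r_{m+i}}$, together with \eqref{drop} gives
$d(\xi)\le\dim\Pi-1$.
\end{proof}

\begin{proof}[Proof of theorem \ref{dimension}(b)]
The algebra $\mathcal B_r$ is non-zero, so $\Sing(\Mbar)$ is non-empty by
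proposition \ref{points}. For any point $\xi$, choose $J$ as above. Proposition
\ref{radius} and lemma \ref{packets}(a) for $\Phi=\Pf_J$, followed by
proposition \ref{bernstein} for $Q_i=M_{r_{m+i}}$, give $d(\xi)\le\dim\Pi$. If
the inequality were always strict, the last assertion of lemma \ref{garding}
would apply with $d=\dim\Pi$. It would contradict lemma \ref{generic} for
$N=M_{r_m}$.
\end{proof}

\section{Applications}\label{sec_appl}

\subsection{Families}

Let $R$ and $M$ be as in theorem \ref{families}. Write $R$ as a quotient of
$\OO[\![x_1,\dots,x_h]\!]$. The standard covering of $(\Spf R)^{\mathrm{rig}}$
consists of the affinoids $\Sp A$ defined by $|x_i|\le\rho$, for
$\rho\in p^{\Q}$ with $\rho<1$. The quotient norm on $A$ is as required in
lemma \ref{basis}. The completed tensor product in the theorem is by definition
$\varprojlim_sM_{A,s}$.

\begin{proof}[Proof of theorem \ref{families}]
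Let $R_x$ be the image of $R$ in the residue field of $x$, and let
$M_x=M\otimes_RR_x$. The $\OO$-torsion-free quotient of $M_x$ is a lattice in
the dual of $\Pi[\mm_x]$. As $R_x/\varpi$ is artinian, $M_x/\varpi$ has a
finite filtration by quotients of $M/\mm M$. So (a) follows from proposition
\ref{serre} and theorem \ref{main}.

If $M$ is flat, then $M_x$ is torsion-free and $M/\mm M$ is a quotient of
$M_x/\varpi$. So in (b) the module $M/\mm M$ is nilpotent, and all members of
the family are $Z(\g)$-finite.

It remains to show that each $z\in Z(\g)$ satisfies a monic equation over $A$.
By lemma \ref{basis} it suffices to do so on $M_{A,s}$ for $s=s_0$. By the same
lemma, a large power of the product of such equations modulo the minimal primes
of $A$ will do. So we may replace $A$ by a quotient which is a domain.

Let $v=(e_1,\dots,e_a)\in M_{A,s}^a$. A polynomial in $z$ kills $M_{A,s}$ if
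and only if it kills $v$, and likewise in each fibre. Let $Z_l\subset\Sp A$ be
the locus where $v,zv,\dots,z^lv$ are linearly dependent. It is Zariski closed,
being defined by minors in the basis $\Sigma$, and the $Z_l$ cover $\Sp A$. By
Noether normalisation and Baire's theorem, $\Sp A$ is not a countable union of
proper closed subsets. Take $l$ minimal with $Z_l=\Sp A$.

Then $z$ satisfies a monic equation of degree $l$ over the fraction field of
$A$. Outside $Z_{l-1}$ it specialises to the minimal polynomial of $z$ on the
fibre, whose roots have absolute value at most $\|z\|_s$. So its coefficients
are bounded. By the Riemann extension theorem \cite[Thm.~1.6]{Lut} they lie in
the normalisation of $A$. This is finite over $A$, so $z$ is integral over $A$.
\end{proof}

\begin{proof}[Proof of corollary \ref{global}]
The module $\widetilde H_i$ is finitely generated over $\Lambda$, and
$\widetilde H^i[1/p]=\Hom^{\mathrm{cont}}_{\OO}(\widetilde H_i,L)$, see
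\cite{CE}. Apply theorem \ref{families}(a), taking for $R$ the image of the
Hecke algebra under $x$, and for $M$ the base change of $\widetilde H_i$
to~$R$.
\end{proof}

\subsection{Representations of small dimension}

\begin{proof}[Proof of corollary \ref{small}]
(a) If $\Pi$ is not $Z(\g)$-finite, then $\Sing(\pi)$ contains a non-nilpotent
$\xi$. Its generic value has a non-zero component in some
$\g_j\otimes_{\Qp}\Qp(X_C)$. This is an absolutely simple Lie algebra over the
field $F_j\otimes_{\Qp}\Qp(X_C)$. Its non-zero adjoint orbits have dimension at
least $2h_j^\vee-2$, the dimension of the minimal nilpotent orbit
\cite{CM,Wang}. So $d(\xi)\ge[F_j:\Qp](h_j^\vee-1)$, and theorem
\ref{dimension}(a) gives a contradiction.

(b) Take for $K$ the product of a central subgroup and an open subgroup of the
derived group. The first factor acts by a character. So the restriction of
$\Pi$ to the second factor is admissible, of the same dimension, and it is
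finite under the centre of its enveloping algebra if and only if $\Pi$ is
$Z(\g)$-finite. Now apply (a) with $h^\vee=2$. Conversely, coadjoint orbits
have dimension at most $2[F:\Qp]$, so theorems \ref{main} and
\ref{dimension}(b) give the bound.
\end{proof}

\end{document}
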